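\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\conv}{conv}
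\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Singularities on Fano type fibrations with bounded generic fiber]{Asymptotically optimal bound for singularities on Fano type fibrations with bounded generic fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)\to Z$ be an lc-trivial fibration of relative dimension $d$ whose log discrepancies over a point $z\in Z$ are at least $\epsilon\le 1$. When the generic fiber is a rational curve, B.~Chen found the best lower bound $\delta$ for the minimal log discrepancy of $(Z,B_Z+M_Z)$ at $z$; it is asymptotic to $\epsilon^2/2$. We extend this asymptotic formula to every $d$. If the generic fiber $F$ is an $\eta$-lc weak Fano variety on which $B$ is effective, then one may take
\[
\delta=\frac{\epsilon^{d+1}}{(-K_F)^d+C\epsilon^{1/d}},\qquad C=C(d,\eta).
\]
Both the exponent and the leading constant are optimal in every relative dimension. For instance, the best $\delta$ for fibrations with general fiber $\PP^d$ is asymptotic to $\epsilon^{d+1}/(d+1)^d$.
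\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$, varieties are quasi-projective, and $\NN=\{1,2,\dots\}$.

The base of a Mori fiber space can be more singular than its total space. M\textsuperscript{c}Kernan conjectured that the loss is bounded, and Shokurov refined this by means of the canonical bundle formula
\[
K_X+B\sim_\RR\pi^*(K_Z+B_Z+M_Z)
\]
of an lc-trivial fibration $\pi:(X,B)\to Z$. The notation is recalled in Section~\ref{sec:prelim}.

\begin{conjecture}[Shokurov, see {\cite[Conjecture 1.5]{HJL22}}]\label{conj}
For $d\in\NN$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $\pi:(X,B)\to Z$ is an lc-trivial fibration of relative dimension $d$ with generic fiber of Fano type, and $\mld(X/Z\ni z,B)\ge\epsilon$ at a point $z$ of positive codimension, then $\mld(Z\ni z,B_Z+M_Z)\ge\delta$ for some effective representative $M_Z$ of the moduli part.
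\end{conjecture}

\begin{remark}
(a) Birkar \cite{Bir16,Bir23} proved the existence of $\delta$ for $\epsilon$-lc pairs, in the language of generalized pairs. Birkar and B.~Chen \cite{BC24} treated Fano fibrations that are only vertically $\epsilon$-lc. Polynomial bounds for the related problem of thresholds and volumes of Fano varieties are given in \cite{BDY26}.

(b) For $d=1$ the best $\delta$ is known. It is $\epsilon-1/2$ for $\epsilon\ge1$, by Han, Jiang and Luo \cite{HJL22}. For $\frac1{n+1}\le\epsilon\le\frac1n$, B.~Chen \cite{Che22} showed that it is
\begin{equation}\label{eq:chen}
\frac{(2n+1)\epsilon-1}{2n(n+1)}=\frac{\epsilon^2}{2}+O(\epsilon^4).
\end{equation}

(c) For toric fibrations the optimal order of $\delta$ is $\epsilon^{2^d}$; see \cite{Amb22,Che23}. In the extremal examples with $d\ge2$, the general fiber becomes more and more singular as $\epsilon\to0$. For toric Mori fiber spaces with a fixed general fiber, Alexeev and Borisov \cite{AB14} obtained a bound of order $\epsilon^{d+1}$.
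\end{remark}

In relative dimension one the general fiber is always $\PP^1$. So it is natural to ask what \eqref{eq:chen} becomes when the general fiber is $\PP^d$, or any Fano variety with singularities bounded independently of $\epsilon$. Our answer is that the exponent $2$ in \eqref{eq:chen} is $d+1$, and that the denominator $2$ is the anticanonical degree of the fiber. Nothing is assumed to be toric, and there is no condition on the coefficients of $B$ or on the special fibers.

\begin{theorem}\label{thm:main}
For $d\in\NN$ and $0<\eta\le1$ there is a constant $C=C(d,\eta)$ with the following property. Let $\pi:(X,B)\to Z$ be an lc-trivial fibration and let $z\in Z$ be a point of positive codimension. Assume that
\begin{enumerate}
\item $\dim X-\dim Z=d$,
\item $\mld(X/Z\ni z,B)\ge\epsilon$, where $0<\epsilon\le1$, and
\item the generic fiber $F$ is $\eta$-lc, $-K_F$ is nef and big, and $B|_F\ge0$.
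\end{enumerate}
Then the moduli part has a representative $M_Z\ge0$ with
\[
\mld(Z\ni z,B_Z+M_Z)\ \ge\ \delta:=\frac{\epsilon^{d+1}}{(-K_F)^d+C\epsilon^{1/d}}.
\]
\end{theorem}

Neither the exponent $d+1$ nor the coefficient $(-K_F)^d$ can be improved.

\begin{example}\label{exa}
Let $F$ be a $\QQ$-factorial toric Fano variety of dimension $d$ and Picard number one, such as $\PP^d$. By Lemma~\ref{lem:example}, for every small $\epsilon>0$ there is an $\epsilon$-lc Fano fibration $\pi:X\to\mathbb A^1$ with general fiber $F$ whose central fiber has multiplicity
\[
\mu=\big((-K_F)^d+O(\epsilon)\big)\,\epsilon^{-d-1}.
\]
Let $B$ be $1/m$ times a general member of $|-mK_X|$, with $m$ large and divisible. Then $(X,B)$ is $\epsilon$-lc, and the origin has coefficient at least $1-1/\mu$ in the discriminant.
\end{example}

Given a class $\mathcal P$ of Fano varieties, let $\delta(\mathcal P,\epsilon)$ be the best constant in Conjecture~\ref{conj} for fibrations whose general fibers lie in $\mathcal P$ and whose boundary is effective on the generic fiber.

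\begin{corollary}\label{cor:classes}
As $\epsilon\to0$, the number $\delta(\mathcal P,\epsilon)$ is asymptotic to
\begin{enumerate}
\item $\epsilon^{d+1}/(d+1)^d$ if $\mathcal P=\{\PP^d\}$, or if $\mathcal P$ consists of all K\"ahler--Einstein Fano manifolds of dimension $d$;
\item $\epsilon^3/9$ if $\mathcal P$ consists of all del Pezzo surfaces with Du Val singularities;
\item $\epsilon^4/64$ if $\mathcal P$ consists of all smooth Fano threefolds;
\item $\epsilon^4/72$ if $\mathcal P$ consists of all Gorenstein canonical Fano threefolds.
\end{enumerate}
\end{corollary}

For M\textsuperscript{c}Kernan's conjecture we obtain the following. Its second assertion is asymptotically sharp by Example~\ref{exa}.

\begin{corollary}\label{cor:mck}
Let $\pi:X\to Z$ be a contraction of normal varieties of relative dimension $d$. Assume that $X$ is $\epsilon$-lc with $0<\epsilon\le1$, that $-K_X$ is nef and big over $Z$, and that the generic fiber is $\eta$-lc. Let $\delta$ be as in Theorem~\ref{thm:main}. Then
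\begin{enumerate}
\item $Z$ is $\delta$-lc whenever $K_Z$ is $\QQ$-Cartier;
\item the fibers over codimension one points of $Z$ have all multiplicities at most $1/\delta$.
\end{enumerate}
\end{corollary}

\begin{remark}
(a) For $d=1$ one can take $C=0$ by \cite{Che22}. This fails already for $d=2$. Let $F$ be a smooth del Pezzo surface of degree one, and divide $F\times\mathbb A^1$ by the product of the Bertini involution and $u\mapsto-u$. The quotient has singularities of types $\frac12(1,1,0)$ and $\frac12(1,1,1)$, so it is canonical. It has a double fiber although $(-K_F)^2=1$.

(b) Theorem~\ref{thm:main} holds for all $0<\epsilon\le1$, but it is optimal only as $\epsilon\to0$. For $d\ge2$ we do not obtain an exact formula like the left side of \eqref{eq:chen}. We also do not compute $C$.
\end{remark}

As in \cite{HJL22,Che22}, the main theorem reduces to a statement over a curve.

\begin{theorem}\label{thm:curve}
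For $d\in\NN$ and $0<\eta\le 1$ there is $C=C(d,\eta)$ such that, under the hypotheses of Theorem~\ref{thm:main}, if $Z$ is a curve and $B$ is a $\QQ$-divisor, then
\[
\lct(X/Z\ni z,B;\pi^*z)\ge\frac{\epsilon^{d+1}}{(-K_F)^d+C\epsilon^{1/d}}.
\]
\end{theorem}

We outline the proof. A divisor $S$ computing the threshold is an lc place of a bounded complement. It therefore lies in a cone of monomial valuations whose walls have bounded slopes. This use of complements and toroidal models follows Birkar \cite{Bir21,Bir23}. If the threshold is too small, we look for a lattice point of the cone that lies near the ray of $S$ and has log discrepancy less than $\epsilon$. Dirichlet's theorem, used as in the toric case \cite{AB14}, gives the correct order.

The constant matters only when the cone has dimension $d+1$. Then the gradients of the log discrepancy function lie in Newton--Okounkov bodies of $-K_F$. These bodies vary with the valuation. We cut the cone into chambers by the hyperplanes of slope $O(1/\epsilon)$, and show that the bodies are almost constant on each chamber. Minkowski's theorem and a sharp volume inequality (Lemma~\ref{lem:convex}) produce a lattice point, and integrality forces it to stay in the closed chamber of $S$.

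Lemma~\ref{lem:convex} rests on the symmetric Mahler inequality. We include a full proof of that inequality in Appendix~\ref{app:mahler} and claim no originality for it.

\section{Preliminaries}\label{sec:prelim}

Our terminology for the minimal model program is that of \cite{KM98,BCHM10}.

\subsection{Sub-pairs and singularities}
A \emph{sub-pair} $(X,B)$ is a normal variety with an $\RR$-divisor such that $K_X+B$ is $\RR$-Cartier. We write $a(E,X,B)$ for the log discrepancy of a prime divisor $E$ over $X$. Let $\pi:X\to Z$ be a contraction and let $z\in Z$ have positive codimension. We say that $E$ lies \emph{over $z$} if its center maps onto $\bar z$. The infimum of $a(E,X,B)$ over these $E$ is $\mld(X/Z\ni z,B)$. It is non-negative exactly when $(X,B)$ is lc over a neighborhood of $z$. In that case it is computed on any log resolution on which the preimage of $\bar z$ is part of the simple normal crossing divisor \cite[\S2.2]{HJL22}. If $z$ has codimension one, $\lct(X/Z\ni z,B;\pi^*\bar z)$ is the largest $s$ such that $(X,B+s\pi^*\bar z)$ is lc over $z$.

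If $K_X+B\sim_\RR0/Z$, then every normal birational model of $X$ that is proper over $Z$ carries a unique sub-pair with the same log discrepancies. We call it the \emph{crepant transform}.

\subsection{Canonical bundle formula}
All lc-trivial fibrations that we use have $B$ effective on the generic fiber. Such a fibration is a contraction $\pi:X\to Z$ of normal varieties with a sub-pair $(X,B)$, lc on the generic fiber, such that $K_X+B\sim_\RR0/Z$. The coefficient of a prime divisor $D$ in the \emph{discriminant} $B_Z$ is one minus the threshold of $\pi^*D$ over the generic point of $D$. The canonical bundle formula then defines the \emph{moduli part} $M_Z$ up to $\RR$-linear equivalence. Repeating this on birational models of $Z$ gives b-divisors $\mathbf B$ and $\mathbf M$.

\begin{theorem}[\cite{BFMT25}]\label{thm:bsemi}
If $B$ is a $\QQ$-divisor that is effective on the generic fiber, then $\mathbf M$ is b-semiample.
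\end{theorem}

This theorem is needed only to choose an effective $M_Z$. Our bound for $\mathbf B$ does not depend on it.

\subsection{Boundedness and complements}

\begin{theorem}[{\cite[Theorem 1.1]{Bir21}}]\label{thm:bab}
The $\eta$-lc Fano varieties of dimension $d$ form a bounded family.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.8]{Bir19}}]\label{thm:comp}
There is $n_0=n_0(d)\in\NN$ with the following property. Let $Y$ be of dimension $d+1$ and of Fano type over a curve $Z\ni z$. Let $(Y,S)$ be an lc pair with $S$ reduced and $-(K_Y+S)$ nef over $Z$. Then over a neighborhood of $z$ there is $\Lambda\ge S$ such that $(Y,\Lambda)$ is lc and $n_0(K_Y+\Lambda)\sim0$.
\end{theorem}

\subsection{Toroidal embeddings}\label{ss:toroidal}
Let $(Y,D)$ be a strict toroidal embedding, that is, a Zariski log regular variety \cite{Kat94}. A stratum $O$ determines dual lattices $\sN$ and $\sM$ of rank $\operatorname{codim}O$, and a full-dimensional cone $\sigma\subset\sN_\RR$. The completed local ring at the generic point of $O$ is $\CC(O)[[\sigma^\vee\cap\sM]]$. Each $w\in\sigma$ gives a monomial valuation
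\[
v_w\Big(\sum c_x\chi^x\Big)=\min\{\langle w,x\rangle\mid c_x\ne0\}.
\]
For $f\in\CC(Y)^*$, the function $w\mapsto v_w(f)$ is continuous and piecewise linear on $\sigma$, with finitely many pieces, each given by an element of $\sM$.

Call $w\in\sigma$ \emph{generic} if $\langle w,x\rangle\ne0$ for all nonzero $x\in\sM$. For generic $w$ there is a unique surjective homomorphism $\nu_w:\CC(Y)^*\to\sM$ with $v_w(f)=\langle w,\nu_w(f)\rangle$.

The divisor $K_Y+D$ is Cartier and $(Y,D)$ is lc. Its lc places are exactly the valuations $v_w$ for primitive lattice points $w$ of the cones of the strata.

\begin{theorem}[{\cite[Theorem 2.1]{AK00}, \cite[Theorem 1.1]{ADK13}}]\label{thm:ak}
Let $\mathcal F\to T$ be a surjective morphism of projective varieties and let $\mathcal H\subsetneq\mathcal F$ be closed. There are resolutions $\mathcal Y\to\mathcal F$ and $T'\to T$, with simple normal crossing divisors $\mathcal D$ and $\mathcal E$, such that the induced map $(\mathcal Y,\mathcal D)\to(T',\mathcal E)$ is a toroidal morphism and $\mathcal Y\setminus\mathcal D$ maps isomorphically onto an open subset of $\mathcal F\setminus\mathcal H$.
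\end{theorem}

\subsection{Convex bodies}

\begin{lemma}\label{lem:convex}
For every convex body $\Delta\subset\RR^d$,
\[
\vol\big\{(s,u)\in\RR\times\RR^d\ \big|\ |s-\langle u,x\rangle|<1\text{ for all }x\in\Delta\big\}\ \ge\ \frac{2^{d+1}}{d!\,\vol\Delta}.
\]
\end{lemma}

\begin{proof}
The set is the interior of the polar of the symmetric body
\[
A=\conv\big((\{1\}\times(-\Delta))\cup(\{-1\}\times\Delta)\big).
\]
Rogers and Shephard \cite{RS58} proved that the convex hull of $\Delta$ and $-\Delta$, placed in parallel hyperplanes at distance one, has volume at most $\frac{2^d}{d+1}\vol\Delta$. Hence $\vol A\le\frac{2^{d+1}}{d+1}\vol\Delta$. By Theorem~\ref{thm:mahler}, $\vol A\cdot\vol A^\circ\ge4^{d+1}/(d+1)!$, and the lemma follows.
\end{proof}

This is a form of an inequality conjectured by Makai. For the connection between such inequalities, Mahler's conjecture and Minkowski's theorem, see \cite{ABT16}.

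\section{Log canonical thresholds of fibers over a curve}

In this section $Z$ is a smooth curve, which we shrink around $z$ whenever convenient. We fix a function $t$ with $\Div t=z$ and put $\KK=\CC(Z)$. The contraction $\pi:X\to Z$ has as generic fiber an $\eta$-lc Fano variety $F$ of dimension $d$ over $\KK$, and $V=(-K_F)^d$. A \emph{constant} is a positive number that depends only on $d$ and $\eta$. The same applies to the constants implied by $O(\cdot)$.

By Theorem~\ref{thm:bab}, there is a constant $\ell\in n_0\NN$ such that $-\ell K_F$ is very ample, and only finitely many Hilbert polynomials occur. In particular $\ell^{-d}\le V\le O(1)$. By Kawamata--Viehweg vanishing,
\begin{equation}\label{eq:hilb}
h^0(F,-mK_F)=\frac{V}{d!}m^d+O(m^{d-1})\qquad(m\in\ell\NN).
\end{equation}

\subsection{A complement with a prescribed lc place}

\begin{lemma}\label{lem:complement}
Let $(X,\Theta)$ be an lc sub-pair with rational coefficients such that $K_X+\Theta\sim_\QQ0/Z$ and $(F,\Theta|_F)$ is a klt pair. Let $S$ be a divisor over $z$ with $a(S,X,\Theta)=0$. Then, near $z$, there is an lc sub-pair $(X,\Lambda)$ with
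\[
n_0(K_X+\Lambda)\sim0,\qquad\Lambda|_F\ge0,\qquad a(S,X,\Lambda)=0.
\]
\end{lemma}

\begin{proof}
Take a log resolution $W\to X$ of $\Theta$ and $\pi^*z$ on which $S$ appears, and let $\Theta_W$ be the crepant transform. We may assume that all its vertical components lie in the fiber $W_z$. Fix a small rational $s>0$. Let $D$ be the sum of $(W_z)_{\rm red}$, the strict transform of the horizontal part of $\Theta$, and $1-s$ times the horizontal exceptional divisors. Then
\[
K_W+D\sim_\QQ G:=D-\Theta_W\ge0\quad\text{over }Z.
\]
The divisor $S$ is not a component of $G$, and the horizontal part of $G$ is exceptional over $F$. The pair $(W,D-sW_z)$ is klt. Its boundary is big over $Z$, because its support contains the preimage of the ample divisor $\Theta|_F$.

By \cite{BCHM10}, an MMP over $Z$ for this pair ends with a $\QQ$-factorial model $Y$ on which $G_Y$ is semiample over $Z$. Only components of $G$ are contracted. Thus $S$ and all prime divisors of $F$ survive on $Y$. On the generic fiber $G$ has Iitaka dimension zero, so $G_Y$ is vertical. It is nef over $Z$ and does not contain $S$, so $G_Y=0$ by Zariski's lemma. Therefore $(Y,D_Y)$ is the crepant transform of $(X,\Theta)$. The klt pair $(Y,D_Y-sY_z)$ shows that $Y$ is of Fano type over $Z$.

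Since $-(K_Y+S)\sim_\QQ D_Y-S\ge0$ over $Z$, an MMP over $Z$ for this divisor ends with a model $Y'$ on which $-(K_{Y'}+S')$ is nef. Here $S'$ is the pushforward of $S$, possibly zero. The pair $(Y',S')$ is lc because $S'\le D_{Y'}$. Let $\Lambda'\ge S'$ be given by Theorem~\ref{thm:comp}. By the negativity lemma,
\[
a(E,Y,S)\ge a(E,Y',S')\ge a(E,Y',\Lambda')\ge0
\]
for every $E$. So the crepant transform of $\Lambda'$ on $Y$ is at least $S$, and its crepant transform $\Lambda$ on $X$ has the required properties.
\end{proof}

For the next two subsections we fix $\Lambda$ and $S$ as in the conclusion of the lemma. For $m\in\ell\NN$ put
\[
R_m=H^0(F,m\Lambda|_F)\subset\CC(X).
\]
These $\KK$-vector spaces increase with $m$, and their dimensions are given by \eqref{eq:hilb}.

\subsection{A cone of valuations with bounded slopes}

\begin{proposition}\label{prop:cone}
There are a constant $c\ge1$ and a finite list of normed lattices, depending only on $d$ and $\eta$, with the following property. Some toroidal birational model of $X$ has a stratum whose cone $\sigma\subset\sN_\RR$, of dimension $\rho+1\le d+1$, satisfies the following.
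\begin{enumerate}
\item The function $k(w)=v_w(t)$ belongs to $\sM$, and $k(\sN)=e\ZZ$ with $1\le e\le c$. There are $y_1,\dots,y_s\in\sM$ with
\[
\sigma=\{k\ge0,\ y_1\ge0,\dots,y_s\ge0\}.
\]
The lattice $\sN_0=\sN\cap\ker k$, with the norm $\|u\|=\max_i|y_i(u)|$, belongs to the list.
\item For each primitive $w\in\sigma\cap\sN$ we have $v_w=\ord_E$ with $a(E,X,\Lambda)=0$. The divisor $S$ arises in this way.
\item Write $x\mapsto\bar x$ for the restriction $\sM\to\sM_0:=\operatorname{Hom}(\sN_0,\ZZ)$, and give $\sM_0$ the dual norm. Then
\[
\|\bar\nu_w(f)\|\le cm\qquad\text{for all generic $w\in\sigma$ and all $0\ne f\in R_m$.}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: finitely many toroidal families.}
Embed $F$ by $|-\ell K_F|$ so that $\ell\Lambda|_F$ is cut out by the hyperplane at infinity. The affine coordinates then lie in $R_\ell$. This gives a $\KK$-point of a fixed scheme of finite type over $\CC$. Namely, take the locus, in finitely many Hilbert schemes, of geometrically integral subvarieties not contained in that hyperplane.

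Take an integral locally closed subset $T^\circ$ of this scheme and compactify its universal family. Apply Theorem~\ref{thm:ak}, with $\mathcal H$ the section at infinity, to get $(\mathcal Y,\mathcal D)\to(T',\mathcal E)$. Cover $\mathcal Y$ by finitely many affine charts on which the components of $\mathcal D$ are principal. On each chart fix equations of these components and generators of the coordinate ring. We call all of these \emph{chart functions}. After shrinking $T^\circ$ we may assume that:
\begin{itemize}
\item $T^\circ$ is an affine open subset of $T'\setminus\mathcal E$;
\item $\mathcal Y\setminus\mathcal D$ meets every fiber over $T^\circ$;
\item every chart function is a quotient of two polynomials in the affine coordinates over $\mathcal O(T^\circ)$, whose denominator vanishes identically on no fiber.
\end{itemize}
By Noetherian induction, finitely many such $T^\circ$ cover the parameter scheme. Choose one containing our $\KK$-point. There is a constant $m_1\in\ell\NN$ such that the chart functions restrict on $F$ to quotients of elements of $R_{m_1}$.

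\emph{Step 2: base change.}
The $\KK$-point extends to a morphism $Z\to T'$, and we may assume that $Z\setminus\{z\}$ maps into $T^\circ$. Let $(Y,D)$ be the fiber product of $(\mathcal Y,\mathcal D)$ and $(Z,z)$ over $(T',\mathcal E)$ in the category of fine saturated log schemes. In characteristic zero a dominant toroidal morphism is log smooth, and log smoothness is stable under this base change \cite{Kat89}. So $(Y,D)$ is a strict toroidal embedding \cite{Kat94}, and it is finite over $\mathcal Y\times Z$. The divisor $D$ contains the fiber over $z$. The generic fiber of $Y\setminus D$ is a dense open subset of $F\setminus\Supp\Lambda|_F$. In particular $Y$ is a birational model of $X$, proper over $Z$.

After shrinking $Z$, the crepant transform $\Lambda_Y$ is supported on $D$. Since it is lc, $D-\Lambda_Y$ is an effective $\QQ$-Cartier divisor. For every $E$,
\[
a(E,X,\Lambda)=a(E,Y,D)+\ord_E(D-\Lambda_Y).
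\]
Both terms vanish for $E=S$. Thus $S$ corresponds to a lattice point in the interior of the cone $\sigma$ of a stratum $O$ lying over $z$. The function $w\mapsto v_w(D-\Lambda_Y)$ is linear and non-negative on $\sigma$, and it vanishes at an interior point. Hence it is zero, which proves (2).

Let $z_1,\dots,z_s$ be the chart equations of the components of $\mathcal D$ through the image of the generic point of $O$. Let $\tau_1,\dots,\tau_b$ be equations of the components of $\mathcal E$ through the image of $z$. Up to units,
\[
\tau_j=\prod_iz_i^{A_{ji}}\ \text{ on }\mathcal Y,\qquad\tau_j=t^{n_j}\ \text{ on }Z.
\]
The vector $n=(n_j)$ is not bounded, but there are only finitely many possibilities for the matrix $A$. A chart of $Y$ along $O$ is the saturated pushout of $\ZZ_{\ge0}^s\leftarrow\ZZ_{\ge0}^b\to\ZZ_{\ge0}$, and none of $z_1,\dots,z_s,t$ is a unit there. Dualizing gives
\[
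\sN=\{(y,k)\in\ZZ^s\times\ZZ\mid Ay=kn\},\qquad\sigma=\sN_\RR\cap\RR_{\ge0}^{s+1},
\]
with $y_i(w)=v_w(z_i)$ and $k(w)=v_w(t)$. So $\sN_0=\ker A$ belongs to a finite list. Since $\ord_St>0$, the form $k$ is nonzero. The integer $e$ is the order of $n$ in the torsion subgroup of $\operatorname{coker}A$, so it is bounded. This proves (1).

\emph{Step 3: slopes.}
Renumber so that $y_1,\dots,y_\rho,k$ are linearly independent, and put $g_i=z_i$ for $i\le\rho$. The stratum $O$ has dimension $d-\rho$, and $O\to\mathcal Y$ is quasi-finite. So there are chart functions $g_{\rho+1},\dots,g_d$ whose restrictions to $O$ are algebraically independent.

Let $w$ be generic. A nonzero polynomial over $\KK$ in $g_{\rho+1},\dots,g_d$ has $\nu_w\in\ZZ k$. Distinct monomials in $g_1,\dots,g_\rho$ have distinct values of $\nu_w$ modulo $\ZZ k$. Hence, for a nonzero polynomial $Q$ over $\KK$,
\begin{equation}\label{eq:gauss}
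Q(g)\ne0\qquad\text{and}\qquad\|\bar\nu_w(Q(g))\|\le\deg Q.
\end{equation}

Let $0\neq f\in R_m$ and $L\in\NN$. Consider the $L^{d+1}m^d$ products
\[
g_1^{a_1}\cdots g_d^{a_d}f^j,\qquad0\le a_i<Lm,\quad0\le j<L.
\]
After multiplication by a common denominator they lie in $R_{(dm_1+1)Lm}$, which has dimension $O(L^dm^d)$. So they are linearly dependent when $L$ is a sufficiently large constant. This gives a nontrivial relation $\sum_jQ_j(g)f^j=0$ with $\deg Q_j\le dLm$. Two of its nonzero terms have the same valuation. For the corresponding indices $j\ne j'$,
\[
(j'-j)\,\nu_w(f)=\nu_w(Q_j(g))-\nu_w(Q_{j'}(g)).
\]
Now \eqref{eq:gauss} gives $\|\bar\nu_w(f)\|\le2dLm$.
\end{proof}

Put $\Pi=\{w\in\sN_\RR\mid k(w)=1\}$ and $P=\sigma\cap\Pi$. Generic points are dense in the polyhedron $P$. Therefore, for $0\ne f\in R_m$, the function $w\mapsto v_w(f)/m$ is $c$-Lipschitz on $P$.

\subsection{Newton--Okounkov bodies on a chamber}\label{ss:chamber}
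In this subsection $\rho=d$, so $O$ is a closed point. Volumes in $(\sM_0)_\RR$ are normalized by the lattice $\sM_0$. For generic $w\in P$ let
\[
\Delta_w=\overline{\conv}\,\{\bar\nu_w(f)/m\mid m\in\ell\NN,\ 0\ne f\in R_m\}.
\]
This is a Newton--Okounkov body of $-K_F$ in the spirit of \cite{LM09,KK12}. It lies in the ball of radius $c$.

\begin{lemma}\label{lem:okounkov}
For generic $w\in P$ and $m\in\ell\NN$,
\[
e\cdot\#\bar\nu_w(R_m\setminus0)\ge\dim_\KK R_m\qquad\text{and}\qquad d!\,e\vol\Delta_w\le V.
\]
\end{lemma}

\begin{proof}
We first show that $\nu_w$ takes exactly $\dim_\KK R_m$ values modulo $\ZZ k$ on $R_m\setminus0$. Choose $f_1,\dots,f_q\in R_m$ representing the distinct classes. They are linearly independent over $\KK$.

Two elements with the same $\nu_w$ have proportional leading terms in $\CC[[\sigma^\vee\cap\sM]]$. So the value of any nonzero $f\in R_m$ can be increased by subtracting some $\alpha t^jf_i$ with $\alpha\in\CC$ and $j\in\ZZ$. The values of $v_w$ on $R_m\setminus 0$ lie in finitely many cosets of $\ZZ$. Hence iteration writes $f$ as a $\CC((t))$-linear combination of the $f_i$ in the fraction field of $\widehat{\mathcal O}_{Y,O}$.

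The space $R_m\otimes_\KK\CC((t))$ injects into this field. Indeed, $Y\times_Z\operatorname{Spec}\CC[[t]]$ is integral because $F$ is geometrically integral, and its completed local ring at $O$ is $\widehat{\mathcal O}_{Y,O}$. So $q=\dim_\KK R_m$. The kernel of $\sM/\ZZ k\to\sM_0$ has order $e$, which gives the first inequality.

Every element of $\CC(X)$ is a quotient of two elements of some $R_m$. So the semigroup of pairs $(m,\bar\nu_w(f))$ generates the group $\ell\ZZ\times\sM_0$. By Khovanskii's theorem \cite[Proposition 2.1]{LM09},
\[
\#\bar\nu_w(R_m\setminus0)\sim m^d\vol\Delta_w\qquad(m\to\infty).
\]
Represent the $e$ elements of the above kernel by rational functions and clear denominators. We obtain $e$ elements of some $R_{m'}$ with equal $\bar\nu_w$ and distinct classes in $\sM/\ZZ k$. Multiplication by them shows that
\[
e\cdot\#\bar\nu_w(R_m\setminus0)\le\dim_\KK R_{m+m'}.
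\]
Letting $m\to\infty$ gives the second inequality.
\end{proof}

For $m_0\in\ell\NN$ put
\[
\mathcal U=\{x\in\sM\mid0<\|\bar x\|\le2cm_0\}.
\]
The elements of $\mathcal U$ cut out a locally finite hyperplane arrangement in $\Pi$. The connected components of its complement are called \emph{$m_0$-chambers}. Since $\|\bar y_i\|\le1$, the polyhedron $P$ is a union of closures of $m_0$-chambers.

\begin{lemma}\label{lem:chamber}
There are constants $m_2,c_2,C_2$ with the following property. For every $m_0\ge m_2$ and every $m_0$-chamber $\mathcal C\subset P$, there is a convex body $\Delta\subset(\sM_0)_\RR$ such that
\begin{enumerate}
\item $\Delta_w\subset\Delta$ for all generic $w\in\mathcal C$;
\item $d!\,e\vol\Delta\le V+C_2m_0^{-1/d}$;
\item $\max_{x,x'\in\Delta}\langle u,x-x'\rangle\ge c_2\|u\|$ for all $u\in(\sN_0)_\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\ne f\in R_{m_0}$. Two adjacent domains of linearity of $w\mapsto v_w(f)$, with linear forms $x\ne x'$, meet along the hyperplane defined by $x-x'$. By Proposition~\ref{prop:cone}(3), $x-x'\in\mathcal U$. So $\nu_w(f)$ is the same for all generic $w\in\mathcal C$. Consequently the polytope
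\[
\Delta_0=\frac1{m_0}\conv\bar\nu_w(R_{m_0}\setminus0)
\]
does not depend on the generic point $w\in\mathcal C$, and it is contained in every such $\Delta_w$.

The polytope $m_0\Delta_0$ lies in a ball of radius $cm_0$. It therefore contains at most $m_0^d\vol\Delta_0+O(m_0^{d-1})$ lattice points. By Lemma~\ref{lem:okounkov} and \eqref{eq:hilb},
\[
V-O(1/m_0)\le d!\,e\vol\Delta_0\le d!\,e\vol\Delta_w\le V.
\]
For $m_0$ larger than a constant, $\vol\Delta_0$ is thus bounded below by a constant. Since $\Delta_0$ has diameter at most $2c$, it satisfies (3) for a suitable constant $c_2$.

Let $x\in\Delta_w$ have distance $r>0$ from $\Delta_0$. The homothety with center $x$ and ratio $r/4c$ maps $\Delta_0$ into $\Delta_w\setminus\Delta_0$. Hence
\[
(r/4c)^d\vol\Delta_0\le O(1/m_0),
\]
so $r\le C'm_0^{-1/d}$ for a constant $C'$. Let $\Delta$ be the closed neighborhood of $\Delta_0$ of radius $C'm_0^{-1/d}$. It satisfies (1) and (3), and $\vol\Delta\le\vol\Delta_0+O(m_0^{-1/d})$ gives (2).
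\end{proof}

\subsection{Proof of Theorem~\ref{thm:curve}}

\begin{proof}
\emph{Step 1: reduction to a lattice problem.}
The anticanonical model of $F$ is an $\eta$-lc Fano variety of the same degree, and the pushforward of $B|_F$ to it is effective. Passing to a crepant transform, we may assume that $F$ is Fano.

Let $\Gamma_F$ be $1/j$ times a general member of $|-jK_F|$, with $j$ large and divisible. Extend it to a $\QQ$-divisor $\Gamma$ with $K_X+\Gamma\sim_\QQ0/Z$. After subtracting a multiple of $\pi^*z$, we have $\mld(X/Z\ni z,\Gamma)\ge1$. For small rational $s>0$, the divisor $(1-s)B+s\Gamma$ satisfies the hypotheses of the theorem and is klt on $F$. Computing on one log resolution shows that its threshold tends to that of $B$ as $s\to0$. So we may assume that $(F,B|_F)$ is klt.

Put $\lambda=\lct(X/Z\ni z,B;\pi^*z)\in\QQ_{>0}$, and let $S$ be a divisor over $z$ that computes it. Apply Lemma~\ref{lem:complement} to $\Theta=B+\lambda\pi^*z$, and then apply Proposition~\ref{prop:cone}. Near $z$ there are $m\in\ell\NN$ and $h\in\CC(X)^*$ with
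\[
\Div h=m(B+\lambda\pi^*z-\Lambda).
\]
We have $h\in R_m$ because $B|_F\ge0$. No bound on $m$ will be needed. For every divisor $E$ over $z$,
\[
a(E,X,B)=a(E,X,\Lambda)+\lambda\ord_Et-\tfrac1m\ord_Eh.
\]
Let $w_S\in P$ be the point on the ray of $S$. By Proposition~\ref{prop:cone}(2) and the hypothesis on $\mld(X/Z\ni z,B)$, we obtain $v_{w_S}(h)=0$ and
\begin{equation}\label{eq:key}
\lambda k(w)-\tfrac1mv_w(h)\ge\epsilon\qquad\text{for all }w\in\sigma\cap\sN\text{ with }k(w)>0.
\end{equation}
We decompose each $w\in\sN_\RR$ as
\[
w=k(w)\,w_S+u(w),\qquad u(w)\in(\sN_0)_\RR.
\]

\emph{Step 2: the order of magnitude.}
Choose $w_1\in\sN$ with $k(w_1)=e$. By Dirichlet's theorem there are an integer $1\le j\le O(\epsilon^{-\rho})$ and $u_0\in\sN_0$ such that $w=jw_1+u_0$ satisfies $\|u(w)\|\le\epsilon/2c$. Each $y_i(w)$ is an integer and is at least $-\|u(w)\|>-1$. Hence $w\in\sigma$. The Lipschitz bound gives $|v_w(h)|/m\le\epsilon/2$, so \eqref{eq:key} gives $\lambda ej\ge\epsilon/2$. Thus
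\begin{equation}\label{eq:order}
\lambda\ge\epsilon^{\rho+1}/C_1
\end{equation}
for a constant $C_1$.

If $\rho<d$, this proves the theorem with $C=C_1$. If $\rho=d$ and $\epsilon\ge\epsilon_0$ for some constant $\epsilon_0$, it proves the theorem with $C=C_1\epsilon_0^{-1/d}$. So from now on $\rho=d$ and $\epsilon$ is smaller than a constant of our choice.

\emph{Step 3: the leading constant.}
Let $m_0$ be the largest multiple of $\ell$ with
\begin{equation}\label{eq:m0}
4cm_0\epsilon\le c_2.
\end{equation}
As $\epsilon$ is small, $m_0\ge m_2$ and $1/m_0=O(\epsilon)$. Choose an $m_0$-chamber $\mathcal C\subset P$ whose closure contains $w_S$, and let $\Delta$ be given by Lemma~\ref{lem:chamber}. By part (2) of that lemma, it suffices to prove
\begin{equation}\label{eq:goal}
\lambda\cdot d!\,e\vol\Delta\ge\epsilon^{d+1}.
\end{equation}

Suppose that \eqref{eq:goal} fails. Consider the symmetric convex set
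\[
\mathcal K=\big\{w\in\sN_\RR\ \big|\ |\lambda k(w)-\langle u(w),x\rangle|<\epsilon\text{ for all }x\in\Delta\big\}.
\]
In the coordinates $(k,u)$ the lattice $\sN$ has covolume $e$. By Lemma~\ref{lem:convex},
\[
\vol\mathcal K\ge\frac{\epsilon^{d+1}}{\lambda}\cdot\frac{2^{d+1}}{d!\,\vol\Delta}>2^{d+1}e.
\]
Minkowski's theorem gives a nonzero $w\in\mathcal K\cap\sN$, and we may assume that $k(w)\ge0$. Write $u=u(w)$. For $x,x'\in\Delta$ we have $\langle u,x-x'\rangle<2\epsilon$. So Lemma~\ref{lem:chamber}(3) and \eqref{eq:m0} give
\[
\|u\|<\frac{2\epsilon}{c_2}\le\frac1{2cm_0}.
\]
Nonzero elements of $\sN_0$ have norm at least $1$, so $k(w)>0$.

We claim that $w/k(w)$ lies in $\overline{\mathcal C}$. Let $x\in\mathcal U$ be positive on $\mathcal C$. Then $\langle w_S,x\rangle\ge0$, so
\[
\langle w,x\rangle\ge\langle u,\bar x\rangle>-1.
\]
The left side is an integer, so it is non-negative. This proves the claim. In particular $w\in\sigma$.

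The function $w'\mapsto v_{w'}(h)/m$ is continuous and piecewise affine on the convex set $\overline{\mathcal C}$, and it vanishes at $w_S$. By Lemma~\ref{lem:chamber}(1), all its gradients on $\mathcal C$ belong to $\Delta$. Following the segment from $w_S$ to $w/k(w)$, we get
\[
\tfrac1mv_w(h)\ge\min_{x\in\Delta}\langle u,x\rangle.
\]
Since $w\in\mathcal K$, it follows that
\[
\lambda k(w)-\tfrac1mv_w(h)\le\max_{x\in\Delta}\big(\lambda k(w)-\langle u,x\rangle\big)<\epsilon.
\]
This contradicts \eqref{eq:key}.
\end{proof}

\section{Proofs of main theorems}

The reduction to a curve is the usual one; compare \cite{Bir16,HJL22}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $B$ be a $\QQ$-divisor, and take $C$ from Theorem~\ref{thm:curve}. Let $D$ be a prime divisor with center $\bar z$ on a resolution $Z'\to Z$. Let $(X',B')\to Z'$ be the crepant transform on the normalization of the main component of $X\times_ZZ'$. Its generic fiber is $F$, and its minimal log discrepancy over the generic point of $D$ is at least $\epsilon$.

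Restrict this fibration to a general complete intersection curve in $Z'$, near a point where the curve meets $D$. By Bertini's theorem a log resolution restricts to a log resolution, and the components over $D$ keep their coefficients and multiplicities. So the threshold and the relative minimal log discrepancy are unchanged. The new generic fiber is again an $\eta$-lc weak Fano variety of degree $(-K_F)^d$. By Theorem~\ref{thm:curve}, the coefficient of $D$ in $\mathbf B$ is at most $1-\delta$.

Since $(X,B)$ is lc over a neighborhood of $z$, all coefficients of $\mathbf B$ over that neighborhood are at most $1$. By Theorem~\ref{thm:bsemi} we can choose $Z'$ so that $\mathbf M$ descends to a semiample divisor on it. We may also assume that $\Supp\mathbf B_{Z'}$ and the preimage of $\bar z$ form a simple normal crossing divisor. Let $M'$ be $1/j$ times a general member of $|j\mathbf M_{Z'}|$, with $j$ large and divisible, and let $M_Z$ be its pushforward. Then $(Z',\mathbf B_{Z'}+M')$ is log smooth and is the crepant pullback of $(Z,B_Z+M_Z)$. Hence $\mld(Z\ni z,B_Z+M_Z)\ge\delta$.

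Now let $B$ be an $\RR$-divisor. Among divisors $B'$ supported on $\Supp B$, impose the conditions that $K_X+B'\sim_\RR0/Z$, that $B'|_F\ge0$, and that $(X,B')$ is lc over $z$. They define a rational polyhedron, on which $\mld(X/Z\ni z,B')$ is continuous. So, for any $0<\epsilon'<\epsilon$, we can write $B$ as a convex combination $\sum r_iB_i$ of $\QQ$-divisors that satisfy the hypotheses with $\epsilon'$. Choose $M_{i,Z}\ge0$ for each of them as above. The coefficients of the discriminant are convex functions of the boundary, so
\[
M_Z:=\sum r_i(B_{i,Z}+M_{i,Z})-B_Z
\]
is an effective representative of the moduli part. It satisfies the bound with $\epsilon'$ in place of $\epsilon$. Taking $\epsilon'$ close to $\epsilon$ proves the theorem with the constant $C+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
The largest anticanonical degrees in the four cases are $(d+1)^d$ by \cite{Fuj18}, $9$, $64$ by \cite{IP99}, and $72$ by \cite{Pro05}. Theorem~\ref{thm:main} with $\eta=1$ gives the lower bounds. These degrees are attained by $\PP^d$, $\PP^2$, $\PP^3$ and $\PP(1,1,1,3)$, so Example~\ref{exa} gives the upper bounds.
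\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mck}]
Fix a point $z\in Z$ of positive codimension. We may assume that $Z$ is affine. Then $-K_X$ is semiample by the base point free theorem. Let $B$ be $1/j$ times a general member of $|-jK_X|$, with $j$ large and divisible. Computing on a log resolution adapted to $z$ gives $\mld(X/Z\ni z,B)\ge\epsilon$. Since $B_Z\ge0$, Theorem~\ref{thm:main} gives (1).

If $z$ has codimension one, it also gives $\lct(X/Z\ni z,B;\pi^*\bar z)\ge\delta$. A component of multiplicity $\mu$ forces this threshold to be at most $1/\mu$. This proves (2).
\end{proof}

\appendix

\section{Proof of the lemma in Example~\ref{exa}}

\begin{lemma}\label{lem:example}
Let $F$ be a $\QQ$-factorial toric Fano variety of dimension $d$ and Picard number one. For all small $\epsilon>0$ there is an $\epsilon$-lc toric Fano fibration $X\to\mathbb A^1$ with general fiber $F$ whose central fiber is irreducible of multiplicity $((-K_F)^d+O(\epsilon))\epsilon^{-d-1}$. The implied constant depends on $F$.
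\end{lemma}

\begin{proof}
Let $r_0,\dots,r_d\in\ZZ^d$ be the primitive generators of the fan of $F$. Let $x_0,\dots,x_d$ be the vertices of the simplex $\{x\mid\langle x,r_j\rangle\le1\text{ for all }j\}$. This simplex has volume $(-K_F)^d/d!$, and $\sum\beta_ix_i=0$ for some $\beta_i>0$. Define
\[
\iota:\QQ^d\to\QQ^{d+1},\qquad\iota(u)=(\langle x_0,u\rangle,\dots,\langle x_d,u\rangle).
\]
Its image is the hyperplane $\sum\beta_iy_i=0$, and all coordinates of each $\iota(r_j)$ are at most $1$. With $e_1,\dots,e_d$ the standard basis and $\mathbf 1=(1,\dots,1)$,
\[
|\det(\iota(e_1),\dots,\iota(e_d),\mathbf 1)|=(-K_F)^d.
\]

Choose a basis $b_1,\dots,b_{d+1}$ of $\ZZ^{d+1}$ with $\iota(e_j)\in\QQ b_1+\dots+\QQ b_j$ for all $j$. Let $T$ be a large integer such that $T\iota$ is integral. Define a linear map $\iota_T$ and a primitive vector $p$ by
\[
\iota_T(e_j)=T\iota(e_j)+b_{j+1},\qquad p=(T+1,T,\dots,T).
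\]
Then $b_1,\iota_T(e_1),\dots,\iota_T(e_d)$ is a basis of $\ZZ^{d+1}$. So $\iota_T(\ZZ^d)$ is the kernel of a surjection $k:\ZZ^{d+1}\to\ZZ$. Since $\iota_T/T\to\iota$, for large $T$ we can choose the sign of $k$ so that all its coefficients are positive.

Take the fan whose maximal cones are spanned by $p$ and $d$ of the vectors $\iota_T(r_j)$. Its support is $\{k\ge0\}$. It defines a toric Fano fibration $X\to\mathbb A^1$ with general fiber $F$. The central fiber is irreducible of multiplicity
\[
k(p)=|\det(\iota_T(e_1),\dots,\iota_T(e_d),p)|=(-K_F)^d\,T^{d+1}+O(T^d).
\]

All coordinates of the generators of the fan are at most $T+c'$, with $c'$ independent of $T$. Suppose that a toric divisor has log discrepancy less than $1/(T+c')$. Then all coordinates of its vector $y\in\ZZ^{d+1}$ are less than $1$, hence non-positive. Since $k(y)\ge0$, this forces $y=0$, which is absurd. So $X$ is $1/(T+c')$-lc. Finally take the largest admissible $T$ with $T+c'\le1/\epsilon$, so that $T=1/\epsilon+O(1)$.
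\end{proof}

\section{The symmetric Mahler inequality}\label{app:mahler}

The following inequality was conjectured by Mahler, who proved it for $n=2$. The case $n=3$ is due to Iriyeh and Shibata \cite{IS20}. The proof below is not ours. It reconstructs from memory an argument, based on a conformal lens and a mass estimate, that we attribute to OpenAI \cite{OAI26}. We give all details, so that nothing depends on that reference.

\begin{theorem}\label{thm:mahler}
Every convex body $A=-A\subset\RR^n$ satisfies $\vol A\cdot\vol A^\circ\ge4^n/n!$.
\end{theorem}

\begin{proof}
By approximation we may assume that $A=\{x\mid|b_i\cdot x|\le1,\ 1\le i\le q\}$, where the vectors $\pm b_i$ correspond bijectively to the facets. Then $A^\circ=\conv\{\pm b_i\}$.

\emph{Step 1: the lens.}
On the closed unit disc put
\[
\Phi(\zeta)=\frac8{\pi^2}\sum_{j\ge1\text{ odd}}\frac{\zeta^j}{j^2}.
\]
For $0\le\theta\le\pi$, standard Fourier series give
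\[
\Phi(e^{\pm i\theta})=x\pm i\psi(x),\qquad x=1-\frac{2\theta}\pi,\qquad\psi(x)=\frac4{\pi^2}\int_0^\theta\log\cot\frac s2\,ds.
\]
The function $\psi$ is positive and real analytic on $(-1,1)$ and vanishes at $\pm1$. Its derivative is unbounded as $x\to1$. The map $\Phi$ is injective on the unit circle. So it maps the open disc conformally onto
\[
L=\{x+iy\mid|x|<1,\ |y|<\psi(x)\}.
\]
The uniform probability measure on the circle becomes $dx/4$ on each of the two boundary arcs of $L$.

Let $\Omega=\{z\in\CC^n\mid b_i\cdot z\in L\text{ for all }i\}$. Let $I$ range over the $n$-element subsets of $\{1,\dots,q\}$ for which $b_I=(b_i)_{i\in I}$ is a basis. For $\zeta$ in the closed polydisc, let $z_I(\zeta)$ be the solution of $b_i\cdot z=\Phi(\zeta_i)$, $i\in I$. Let $P_I$ be the probability that $b_j\cdot z_I(\zeta)\in\overline L$ for all $j$, when $\zeta$ is uniform on the torus $|\zeta_i|=1$.

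\emph{Step 2: $\sum_IP_I\ge1$.}
For $p\in\NN$ define $h:\Omega\to\CC^q$ by $h_i(z)=(\Phi^{-1}(b_i\cdot z))^p$, and let $U=\{|h|<1\}$. The map $h$ is proper from $U$ to the unit ball. It vanishes only at the origin, where $|h|$ is comparable to $|z|^p$. So the cycle $h_*[U]$ has Lelong number $p^n$ at the origin. Lelong's inequality \cite[Chapter III, \S\S5 and 7]{Dem} bounds its volume from below by $p^n\pi^n/n!$. By the Cauchy--Binet formula, this says
\[
\frac{p^n\pi^n}{n!}\le\sum_I\int_U\Big|\det\frac{\partial h_I}{\partial z}\Big|^2.
\]
Subsets with dependent $b_i$ do not appear, as their Jacobians vanish.

In the term $I$, substitute $z=z_I(\zeta)$ with $\zeta_i=r_i^{1/2p}e^{i\theta_i}$. The integrand becomes $(p/2)^n\,dr\,d\theta$. So this term is at most
\[
p^n\pi^n\int_{r_i>0,\ \sum r_i<1}\operatorname{Prob}_\theta\big(z_I(\zeta)\in\Omega\big)\,dr.
\]
The map $z_I$ is continuous on the closed polydisc. By the reverse Fatou lemma, the upper limit of the integral as $p\to\infty$ is at most $P_I/n!$. Hence $\sum_IP_I\ge1$.

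\emph{Step 3: $\sum_IP_I\le4^{-n}n!\,\vol A\cdot\vol A^\circ$.}
For $x$ in the interior of $A$, consider the polytope
\[
Q_x=\{y\in\RR^n\mid|b_j\cdot y|\le\psi(b_j\cdot x)\text{ for all }j\}.
\]
For $s\in\{\pm1\}^I$, let $y_{I,s}(x)$ solve $b_i\cdot y=s_i\psi(b_i\cdot x)$, $i\in I$. By Step 1,
\[
P_I=4^{-n}|\det b_I|\int_A\#\{s\mid y_{I,s}(x)\in Q_x\}\,dx.
\]

For $j\notin I$, the equation $b_j\cdot y_{I,s}(x)=\pm\psi(b_j\cdot x)$ is real analytic on the interior of $A$. It is not an identity. Indeed, near a general point of the facet $b_j\cdot x=1$, the left side has bounded derivative and the right side does not. So for almost every $x$ none of these equations holds.

For such $x$, the points $y_{I,s}(x)$ that lie in $Q_x$ are distinct simple vertices of $Q_x$. Their normal cones are spanned by the vectors $s_ib_i$, $i\in I$, and have disjoint interiors. Thus the corresponding simplices $\conv(0,s_ib_i\mid i\in I)\subset A^\circ$ have disjoint interiors, and
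\[
\sum_I|\det b_I|\cdot\#\{s\mid y_{I,s}(x)\in Q_x\}\le n!\,\vol A^\circ.
\]
Integration over $A$ completes Step 3. Together with Step 2, this proves the theorem.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AB14]{AB14} V.~Alexeev and A.~Borisov, \emph{On the log discrepancies in toric Mori contractions}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem[ABT16]{ABT16} J.~C.~\'Alvarez Paiva, F.~Balacheff and K.~Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. 301 (2016).

\bibitem[ADK13]{ADK13} D.~Abramovich, J.~Denef and K.~Karu, \emph{Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013).

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem[Amb22]{Amb22} F.~Ambro, \emph{On toric Fano fibrations}, arXiv:2212.13862.

\bibitem[BC24]{BC24} C.~Birkar and B.~Chen, \emph{Singularities on vertical $\epsilon$-log canonical Fano fibrations}, arXiv:2412.09382.

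\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BDY26]{BDY26} P.~Bie, P.~Du and Z.~Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.

\bibitem[BFMT25]{BFMT25} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, arXiv:2508.19215.

\bibitem[Bir16]{Bir16} C.~Birkar, \emph{Singularities on the base of a Fano type fibration}, J. Reine Angew. Math. 715 (2016).

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

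\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[Che22]{Che22} B.~Chen, \emph{Optimal bound for singularities on Fano type fibrations of relative dimension one}, arXiv:2210.08469.

\bibitem[Che23]{Che23} B.~Chen, \emph{Effective bound for singularities on toric fibrations}, arXiv:2311.00985.

\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[Fuj18]{Fuj18} K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. 140 (2018).

\bibitem[HJL22]{HJL22} J.~Han, C.~Jiang and Y.~Luo, \emph{Shokurov's conjecture on conic bundles with canonical singularities}, Forum Math. Sigma 10 (2022).

\bibitem[IP99]{IP99} V.~Iskovskikh and Yu.~Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[IS20]{IS20} H.~Iriyeh and M.~Shibata, \emph{Symmetric Mahler's conjecture for the volume product in the 3-dimensional case}, Duke Math. J. 169 (2020).

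\bibitem[Kat89]{Kat89} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Kat94]{Kat94} K.~Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[KK12]{KK12} K.~Kaveh and A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[OAI26]{OAI26} OpenAI, preprint on the symmetric Mahler conjecture, 2026 (cited from memory).

\bibitem[Pro05]{Pro05} Yu.~Prokhorov, \emph{On the degree of Fano threefolds with canonical Gorenstein singularities}, Sb. Math. 196 (2005).

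\bibitem[RS58]{RS58} C.~A.~Rogers and G.~C.~Shephard, \emph{Convex bodies associated with a given convex body}, J. London Math. Soc. 33 (1958).

\end{thebibliography}

\end{document}
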